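# Smoothness and the logarithmic wall singularity for the nonlinear Boltzmann equation in convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the nonlinear cutoff Boltzmann equation in a smooth uniformly convex domain, with diffuse reflection or inflow. We prove that steady non-vacuum solutions with a Gaussian upper bound are $C^\infty$ in the interior, with estimates of every order up to the wall. The same holds for evolving solutions with smooth compatible data. No closeness to equilibrium is assumed. Every moment has an expansion $a_0+\Lambda\,d\log(1/d)+a_1d+O(d^{3/2-\varepsilon})$ in the distance $d$ to the wall. The coefficient $\Lambda$ is explicit, and the expansion can be differentiated any number of times. For steady diffuse reflection, the logarithm occurs wherever the wall temperature has nonzero gradient.

## 1. Introduction

### Previous results

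At a planar wall, the gradients of the macroscopic variables of a rarefied gas diverge logarithmically (Takata and Funagane [16]). For the steady *linearized* equation in a *slab*, this was analysed rigorously by Chen, Liu and Takata [8], by Chen [5], and by Chen and Hsia [6]. The last paper gives the coefficient of the logarithm for hard potentials. Takata and Taguchi [17] predicted, by formal analysis and computation, that the divergence is also logarithmic inside a convex container.

In three dimensions, the regularity of the solution is itself a central problem. The best results for convex domains are the following.

* Guo [11] proved continuity away from the grazing set.
* Guo, Kim, Tonon and Trescases [12] proved weighted $C^1$ estimates for the evolution problem. They also showed that second derivatives need not exist up to the boundary.
* Chen, Hsia and Kawagoe [7] estimated first derivatives for the steady linearized equation.
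* H. Chen and Kim [3] proved that the near-equilibrium steady states of Esposito, Guo, Kim and Marra [9] are $C^{1,\beta}$, $\beta<1$, away from the grazing set. They obtained $W^{1,p}$ bounds, $p<3$, in [4].

See [2] for a recent account. To my knowledge, even interior $C^2$ regularity was unknown. It has been suggested that the singularity of the second derivatives propagates into the interior [3, §1.2], and that high regularity requires a flat boundary [1, Introduction]. We show that the singularity stays at the wall, and we compute it there for the moments.

### Setting

Let $\Omega=\{\rho>0\}\subset\mathbb R^3$ be a bounded convex domain, where $\rho\le1$ is smooth and $\nabla^2\rho$ is negative definite on $\overline\Omega$. These are the smooth domains with positive principal curvatures. Let $n$ be the outward normal and $I=(-\infty,t_*)$, with $t_*<\infty$. We consider
$$
\begin{aligned}
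(\partial_t+v\cdot\nabla_x)F&=Q(F,F)+S&&\text{in }I\times\Omega\times\mathbb R^3,\\
F&=F^{\rm in}:=M\,j[F]+G&&\text{for }x\in\partial\Omega,\ v\cdot n<0,
\end{aligned}\tag{1.1}
$$
where $j[F]=\int F\,(v\cdot n)_+\,dv$. Inflow is the case $M=0$. Diffuse reflection at temperature $T_w$ is the case
$$G=0,\qquad M=(2\pi T_w^2)^{-1}e^{-|v|^2/2T_w}.$$

The collision kernel is $|v-v_*|^\gamma b_0(\cos\vartheta)$, where $\vartheta$ is the deflection angle and $0\le\gamma\le1$. We assume that $b_0\ge0$ is nonzero and smooth on $(-1,1)$, and that $((1-u^2)\partial_u)^lb_0(u)$ is bounded for every $l\ge0$. Hard spheres have $\gamma=1$ and constant $b_0$. We may take $b_0$ even. Write
$$Q(f,g)=Q^+(f,g)-f\nu[g],\qquad \nu[g]=c\,|\cdot|^\gamma*g.$$

A function is *Gaussian* if its absolute value is at most $Ce^{-c|v|^2}$ for some $C,c>0$. It is *G-smooth* if it is smooth up to the boundary and all its derivatives are Gaussian with a common $c$. The data $S,M,G$ are always G-smooth. By Seeley's extension [15], we regard $M,G$ as G-smooth on $I\times\overline\Omega\times\mathbb R^3$.

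Solutions are Gaussian measurable functions that satisfy (1.1) in the sense of distributions and traces. Our only further hypothesis is the absence of vacuum in the distant past:
$$\nu[F]\ge\nu_0>0\quad\text{for }t<t_0,\text{ for some }t_0\le t_*.\tag{H}$$
It is not needed in the two applications in Theorem 3.

For a polynomial $\varphi$, put $F_\varphi(t,x)=\int\varphi F\,dv$.

### New results

**Theorem 1 (smoothness).** *Let $F$ be a solution of (1.1) satisfying (H). After modification on a null set,*
$$F\in C^\infty(I\times\Omega\times\mathbb R^3),\qquad j[F]\in C_b^\infty(I\times\partial\Omega),$$
*and $F$ is continuous up to $\partial\Omega$ for $v\neq0$. There is $c>0$ such that*
$$|Z^\beta F|\le C_\beta e^{-c|v|^2}\tag{1.2}$$
*for every product $Z^\beta$ of the vector fields of Section 3. Each $F_\varphi$ remains bounded under any number of applications of $\partial_t$ and of smooth vector fields on $\overline\Omega$ tangent to $\partial\Omega$.*

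**Theorem 2 (wall singularity).** *Under the same assumptions, write $x=y-d\,n(y)$, with $y\in\partial\Omega$ and $d>0$ small. Then*
$$F_\varphi(t,x)=a_0(t,y)+\Lambda_\varphi(t,y)\,d\log\frac1d+a_1(t,y)\,d+\mathrm{Rem}(t,y,d),$$
*where $a_0,a_1,\Lambda_\varphi\in C_b^\infty(I\times\partial\Omega)$ and*
$$\Lambda_\varphi(t,y)=\int_{v\cdot n(y)=0}\varphi\,\big\{Q(F,F)+S-(\partial_t+v\cdot\nabla_x)F^{\rm in}\big\}(t,y,v)\,dv.\tag{1.3}$$
*For all $l,\beta$ and $\varepsilon>0$,*
$$|\partial_d^l\partial_{t,y}^\beta\mathrm{Rem}|\le C\,d^{3/2-\varepsilon-l}.$$

Thus $\partial_dF_\varphi=\Lambda_\varphi\log(1/d)+O(1)$, and for $l\ge2$,
$$d^{l-1}\partial_d^lF_\varphi\to(-1)^{l-1}(l-2)!\,\Lambda_\varphi.$$
Formula (1.3) is the nonlinear, curved-wall counterpart of the formula of [6].

**Theorem 3.** *Let $S=0$.*

*(a) Let $T_w>0$ be any smooth function on $\partial\Omega$. Theorems 1 and 2 apply to every steady Gaussian solution $F\ge0$, $F\not\equiv0$, with diffuse reflection. At each point $y$ where $\nabla T_w(y)\ne0$, some polynomial $\varphi$ has $\Lambda_\varphi(y)\neq0$.*

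*(b) The conclusions of Theorems 1 and 2 hold on $(0,t_*)$ for every Gaussian solution of the initial-boundary value problem whose initial datum is G-smooth and compatible to all orders.*

Compatibility means that the formal Taylor series in $t$ determined by the equation satisfies the boundary condition.

For our kernels, part (a) covers the steady states of [9]. Part (b) covers the solutions of [11, 12] with these boundary conditions and smooth compatible data. We do not prove new existence results, and we do not treat specular reflection. Convexity cannot be dropped, since discontinuities enter nonconvex domains [13].

### Method and notation

The main step is to find vector fields that are respected, to every order, both by transport from the wall (Lemma 6) and by the collision operator (Proposition 8). We then write an arbitrary solution as a small perturbation of a smooth function. The cube of the resulting linear operator is the sum of a smoothing operator and a small one.

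Tangential vector fields are classical for weakly singular integral equations [18]. Iterating Duhamel's formula to gain compactness goes back to Vidav [19] and is central in [11, 3]. The weight $\alpha$ below is a version of the kinetic distance of [11, 12].

Throughout, $\chi:[0,\infty)\to[0,1]$ is smooth, equals $1$ on $[0,\frac1{20}]$, and vanishes on $[\frac1{10},\infty)$. We put
$$\chi_L(v)=\chi(|v|/L)\,(1-\chi(L|v|)).$$
We fix a Gaussian exponent $c_0$ valid for $F$ and the data, and a number $c_1\in(0,c_0)$.

## 2. Preliminaries and continuity

**Collisions.** Call $B(s_1,s_2)\in C^\infty((0,\infty)^2)$ *admissible* if, for every $l$,
$$B_l:=\sum_{i+j\le l}|(s_1\partial_1)^i(s_2\partial_2)^jB|\lesssim_l(s_1+s_2)^{\gamma-1}.$$
With $p=v+a$, $q=v+b$ and $v_*=v+a+b$, set
$$Q_B(f,g)(v)=\iint\delta(a\cdot b)\,B(|a|,|b|)\,f(p)g(q)\,da\,db.$$
On $a\cdot b=0$ we have $p,q=\frac{v+v_*}2\pm\frac{|v-v_*|}2e$ with $e\in S^2$, and
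$$|p|^2+|q|^2=|v|^2+|v_*|^2,\qquad 4\,\delta(a\cdot b)\,da\,db=|v-v_*|\,dv_*\,de.\tag{2.1}$$
Hence $Q^+=Q_B$ for a symmetric admissible $B$. This is Carleman's representation. Also
$$\nu[f]=Q_{B^\nu}(f,1),\qquad B^\nu=s_1^{\gamma-1}\psi(s_2/s_1),$$
for a suitably normalized $\psi\in C_c^\infty(0,\infty)$.

**Transport.** Let $t_b(x,v)$ be the backward exit time and $x_b=x-t_bv$. Given $\nu$, put
$$E(s)=\exp\Big(-\int_0^s\nu(t-\tau,x-\tau v,v)\,d\tau\Big),$$
$$\mathcal Tg=\int_0^{t_b}E(s)\,g(t-s,x-sv,v)\,ds,\qquad \mathcal Wg=E(t_b)\,g(t-t_b,x_b,v).$$
With $\nu=\nu[F]$, a solution and its outgoing trace satisfy, almost everywhere,
$$F=\mathcal T\big(Q^+(F,F)+S\big)+\mathcal W(Mj+G),\qquad j=j[F].\tag{2.2}$$
Since $|\nu|\lesssim\langle v\rangle$ and $s|v|\le\operatorname{diam}\Omega$, hypothesis (H) gives
$$E(s)\le Ce^{-\nu_0s}.\tag{2.3}$$
We often substitute $v=(x-y)/s$. For $y\in\Omega$ at fixed $s$, and for $(y,s)=(x_b,t_b)$, respectively,
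$$dv=s^{-3}dy,\qquad dv=s^{-4}\,(y-x)\cdot n(y)\,dS_y\,ds.\tag{2.4}$$

**Lemma 4.** *$F$ has a Gaussian representative that satisfies (2.2) everywhere and is uniformly continuous on $I\times\overline\Omega\times K$ for every compact $K\subset\mathbb R^3\setminus\{0\}$.*

*Proof.* Let $\mathfrak K=\{f:|f|\le Ce^{-c_0|v|^2}\}$, with $C$ large. In the weak $L^2$ topology this is a compact metrizable space.

The map $(f,v)\mapsto\nu[f](v)$ is continuous on $\mathfrak K\times\mathbb R^3$. So is $(f,v)\mapsto Q^+(f,f)(v)$, which is a form of Lions' compactness of the gain term [14]. Indeed,
$$Q^+(f,f)(v)=\iint s_1s_2B\,\big\langle \mathfrak Ff(v+s_1\,\cdot),f(v+s_2\,\cdot)\big\rangle_{L^2(S^2)}\,ds_1ds_2,$$
where $\mathfrak F$ is the Funk transform. It is compact, since its eigenvalues $2\pi P_l(0)$ tend to zero. Restricting $s_1,s_2$ to a large compact subinterval of $(0,\infty)$ makes a locally uniformly small error. What remains is the quadratic form of a compact operator, evaluated at $f(v+\cdot)$.

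Write $z=(t,x)$. Choose a Borel representative for which $F(z,\cdot)\in\mathfrak K$ and (H) hold for every $z$. Fix the resulting functions $\nu$ and $Q^+=Q^+(F,F)$. Let $\nu_\delta,Q^+_\delta$ be obtained in the same way from the mollification of $F1_{I\times\Omega}$ in $z$ at scale $\delta$. They are uniformly continuous for bounded $v$.

The averaging lemma [10] bounds $\int u\psi\,dv$ in $H^{1/2}(\mathbb R^4)$, for $\psi\in C_c^\infty$, by the $L^2$ norms of $u$ and $(\partial_t+v\cdot\nabla_x)u$. Apply it to localizations of $F$. It shows that the mollifications converge to $F$ in measure as $\mathfrak K$-valued functions, uniformly on unit time intervals. Hence, for each $L$,
$$e_\delta(z):=\sup_{|v|\le L}\big(|\nu-\nu_\delta|+|Q^+-Q^+_\delta|\big)$$
is bounded and tends to zero in $L^1((t-1,t)\times\Omega)$, uniformly in $t$.

Redefine $F$ everywhere by (2.2). By (2.3), it remains Gaussian with exponent $c_0$. Let $F_\delta$ be the same expression with $\nu_\delta,Q_\delta^+$ and the same $j$. Splitting at $s=\eta$ and using (2.4), we get
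$$\int\chi_L|F-F_\delta|\,dv\le C_L\Big(\eta+\eta^{-3}\|e_\delta\|_{L^1((t-C_L,t)\times\Omega)}\Big).$$
So the left side tends to zero uniformly on $I\times\overline\Omega$.

The source part of $j[\chi_LF_\delta]$ is uniformly continuous. In its wall part, the contribution of $t_b\le\eta$ is uniformly small, because $t_b\gtrsim v\cdot n/|v|^2$ for outgoing $v$. By (2.4), the rest integrates a bounded function against a uniformly continuous kernel with bounded support in $s$.

Thus the flux of the redefined $F$ is uniformly continuous, and we use it as our representative of $j$. Then $\chi_LF_\delta$ is uniformly continuous. Consequently so is $z\mapsto F(z,\cdot)\in L^1$.

It follows that $\nu$ and $Q^+$ agree, for almost every $z$, with functions that are uniformly continuous for bounded $v$. Insert these in (2.2). By (2.4), this changes $F(z,\cdot)$ only on a null set, for each $z$. Since $t_b$ is continuous on $\overline\Omega\times(\mathbb R^3\setminus\{0\})$, the result has the stated properties. ∎

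## 3. The vector fields and transport

On $\mathcal P=I\times\Omega\times(\mathbb R^3\setminus\{0\})$ define $N=\nabla\rho$, $\omega=v/|v|$, and
$$m=\omega\cdot N,\qquad\alpha=\sqrt{\rho+m^2},\qquad\mu=\frac{|v|}{1+|v|},\qquad\sigma=\frac{\alpha\mu}{\alpha+\mu}.$$
Here $\alpha$ measures the chord through $x$ in direction $\omega$, and $\mu$ measures the free path of a slow particle. The weight $\sigma$ is comparable to their minimum.

Extend $n$ smoothly to $\overline\Omega$, with $n=-N/|N|$ in a collar $\{\rho<\rho_0\}$. For a vector field $X(x)$, put
$$\Gamma_X=(X\cdot\nabla n)\otimes n-n\otimes(X\cdot\nabla n),\qquad X^\sharp=X\cdot\nabla_x+(\Gamma_Xv)\cdot\nabla_v.$$
The matrix $\Gamma_X$ is skew, so the flow of $X^\sharp$ rotates velocities. In the collar, $X^\sharp(v\cdot n)=0$.

Our fields $Z$ are the following, where $e_1,e_2,e_3$ is the standard basis.

* **Horizontal fields:** $\partial_t$, and $X^\sharp$ for $X=\rho e_i$ or $X=e_i\times N$.
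* **Vertical fields:** $\sigma|v|\partial_{v_i}$, and $(Av)\cdot\nabla_v$ for
$$A=\rho\,e_i\otimes e_j,\qquad A=N\otimes N,\qquad A=(e_i\times N)\otimes(e_j\times N).$$

They span the tangent space at each point of $\mathcal P$. Over $C^\infty(\overline\Omega)$, the listed matrices generate all smooth matrices that commute with $n\otimes n$ on $\partial\Omega$. The listed $X$ generate all smooth fields tangent to $\partial\Omega$, by the identity
$$(|N|^2+\rho)\,\xi=\rho\Big(\xi+\frac{\xi\cdot N}{\rho}N\Big)+\sum_i(N\times\xi)_i\,e_i\times N.\tag{3.1}$$

Let $\mathcal A$ be the algebra of smooth $f$ on $\mathcal P$ with every $Z^\beta f$ bounded. It is closed under composition with functions smooth near the closure of the range. Call $f>0$ *tame* if $Zf/f\in\mathcal A$ for every $Z$. We use the following rules.

* Products and real powers of tame functions are tame.
* Sums of tame functions are tame. Indeed, $u=f/(f+g)$ satisfies $Zu=u(1-u)(Zf/f-Zg/g)$, so $u\in\mathcal A$.
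* A bounded tame function lies in $\mathcal A$.
* An element of $\mathcal A$ with a positive lower bound is tame.

**Lemma 5.** *(a) $\mathcal A$ contains $C^\infty(\overline\Omega\times S^2)$, $m/\alpha$ and $\rho/\alpha^2$. The functions $\rho,\alpha,|v|,\mu,\sigma$ are tame.*

*(b) The commutator of a horizontal and a vertical field is an $\mathcal A$-combination of vertical fields.*

*Proof.* (a) Let $\mathcal A_0$ be the algebra generated by $C^\infty(\overline\Omega\times S^2)$ and the bounded functions
$$\alpha,\quad\mu,\quad m/\alpha,\quad\rho/\alpha^2,\quad\mu/(\alpha+\mu).$$
For $Z=\sigma|v|\partial_{v_i}$ we have $Zm=\sigma(N_i-m\omega_i)$. For the other fields, $Zm$ is a combination of $m$ and $\rho$ with smooth coefficients. Thus $Zx$, $Zv/|v|$, $Z\rho/\rho$ and $Zm/\alpha$ lie in $\mathcal A_0$. So do $Z\alpha/\alpha$ and $Z\mu/\mu$. Hence $Z\mathcal A_0\subset\mathcal A_0$, which proves (a).

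(b) For $\sigma|v|\partial_{v_i}$, use that $\sigma|v|$ is tame. Next,
$$[X^\sharp,(Av)\cdot\nabla_v]=(A'v)\cdot\nabla_v,\qquad A'=X\cdot\nabla A+[A,\Gamma_X].$$
The derivation $A\mapsto A'$ annihilates $n\otimes n$ in the collar, and $X$ is tangent to $\partial\Omega$. So $A'$ commutes with $n\otimes n$ on $\partial\Omega$. ∎

Put $\ell=|v|t_b$. For $0<\theta<1$, let $s=\theta t_b$ and
$$\Psi_\theta(t,x,v)=(t-s,\,x-\theta\ell\omega,\,v).$$

**Lemma 6.** *The function $\ell$ is tame and $\ell\lesssim\alpha$. For each $Z$,*
$$Z(g\circ\Psi_\theta)=(1+s)\sum_{Z'}c_{Z'}\,(Z'g)\circ\Psi_\theta,\tag{3.2}$$
*with coefficients bounded in $\mathcal A$ uniformly in $\theta$.*

*Proof.* Let $\ell_+$ be the forward distance to the wall. On the chord, $\rho$ vanishes at both ends and has second derivative comparable to $-1$. Taylor's formula gives $\ell+\ell_+\simeq\alpha$. In particular, the values of $\alpha$ along a chord are comparable. This is the velocity lemma of [11].

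The function $u=\ell/\alpha$ solves
$$0=-\alpha^{-2}\rho(x-\alpha u\omega)=P(x,\omega,\alpha u)\,u^2+\frac m\alpha u-\frac\rho{\alpha^2},$$
with $P$ smooth. The $u$-derivative of this expression at the root is $m(x_b,\omega)/\alpha\simeq1$. Repeated implicit differentiation gives $\ell/\alpha\in\mathcal A$. Likewise $\ell_+/\alpha\in\mathcal A$.

Put $y=x-\theta\ell\omega$. The integral formula for second divided differences gives, for $0\le\theta<1$,
$$\rho(y)=(1-\theta)\,\ell\,(\ell_++\theta\ell)\,D_\theta.\tag{3.3}$$
Here $D_\theta$ is an average of $-\frac12\omega\cdot\nabla^2\rho\,\omega$ over the chord. It is bounded in $\mathcal A$ and bounded below, uniformly in $\theta$. Taking $\theta=0$, we find
$$\frac{Z\ell}{\ell}=\frac{Z\ell-Z\ell_+}{\ell+\ell_+}+\frac{\ell_+}{\ell+\ell_+}\,Z\log\frac\rho{D_0}\in\mathcal A.$$
So $\ell$ and $\ell_+$ are tame. By (3.3), $\rho(y)$ is tame uniformly in $\theta$.

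Since $m(y,\omega)-m\in\theta\ell\mathcal A$, we have $(\alpha\circ\Psi_\theta)^2/\alpha^2\in\mathcal A$. Therefore $\sigma\circ\Psi_\theta$ is tame and comparable to $\sigma$. The identity $\theta\ell/\sigma=\theta\ell/\alpha+\theta\ell+s$ now gives
$$\theta\ell\in(1+s)\,(\sigma\circ\Psi_\theta)\,\mathcal A.\tag{3.4}$$

Let $\xi=Zy$. By the chain rule,
$$Z(g\circ\Psi_\theta)=(Zt-Zs)\,\partial_tg+\xi\cdot\nabla_xg+Zv\cdot\nabla_vg,$$
with the derivatives of $g$ evaluated at $\Psi_\theta$. The first term has the required form.

Both $\xi$ and $\xi\cdot N(y)/\rho(y)=Z\log\rho(y)$ lie in $\mathcal A$. By (3.1), $\xi$ is an $\mathcal A$-combination of the listed vectors $X(y)$. Subtract the corresponding combination of the $X^\sharp g$. This leaves
$$\big(Zv-\Gamma_\xi(y)v\big)\cdot\nabla_vg.$$
Now $\xi-Zx\in\theta\ell\mathcal A$. Modulo $\theta\ell|v|\mathcal A$, the vector in parentheses is therefore

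* $0$, if $Z$ is horizontal;
* $A(y)v$, if $Z=(Av)\cdot\nabla_v$;
* $\sigma|v|e_i$, if $Z=\sigma|v|\partial_{v_i}$.

Each of these has the required form. By (3.4), so does the error. ∎

### Norms

Fix $k$ and $0<\lambda\le1$, and put
$$[g]=\sum_{|\beta|\le k}\lambda^{|\beta|}|Z^\beta g|,\qquad w(v)=\mu^{-1}e^{-c_1|v|^2}.$$
Let $\mathsf X_0$ be the Borel functions on $\mathcal P$ with $\|g\|_0=\sup|g|/w<\infty$. Let $\mathsf X_\infty$ be the smooth functions with every $Z^\beta g\in\mathsf X_0$. On it, put $\|g\|_\lambda=\sup\,[g]/w$.

On $I\times\partial\Omega$, let $\mathsf Y_0$ be the bounded Borel functions and $\mathsf Y_\infty=C_b^\infty$. Define their norms in the same way, with weight $1$ and the fields $\partial_t$ and $(e_i\times N)\cdot\nabla_x$.

For a fixed element of $\mathsf X_\infty$ or $\mathsf Y_\infty$,
$$\|g\|_\lambda\to\|g\|_0\qquad(\lambda\to0).\tag{3.5}$$

**Lemma 7.** *Suppose that $|Z^\beta\nu|\lesssim_\beta\langle v\rangle$ for all $\beta$, and that $E(s)\le C_1e^{-\nu_1s}$ with $\nu_1>0$. There is $\lambda(\nu,k)>0$ such that, for $\lambda\le\lambda(\nu,k)$, $g\in\langle v\rangle\mathsf X_\infty$ and $u\in\mathsf Y_\infty$,*
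$$[\mathcal Tg]\le C\int_0^{t_b}e^{-\nu_1s/2}[g](t-s,x-sv,v)\,ds,\qquad[\mathcal W(Mu)]\le C\|u\|_\lambda e^{-c_1|v|^2}.$$
*The constant $C$ depends on $\nu$ only through $C_1,\nu_1$. If $H$ is either of these two functions, then $j[H]\in\mathsf Y_\infty$ and*
$$\|j[H]\|_\lambda\le\sup_{t,\ \rho(x)<\rho_0}\int[H]\,(v\cdot n)_+\,dv.$$
*If $\chi(s/\eta)$ is inserted in $\mathcal T$, or $\chi(t_b/\eta)$ in $\mathcal W$, the first two bounds hold with the extra factor $1_{s\le\eta}$, or $1_{t_b\le\eta}$, uniformly in $\eta$.*

*Proof.* Write
$$\mathcal Tg=t_b\int_0^1E\;g\circ\Psi_\theta\,d\theta,\qquad-\log E=t_b\int_0^\theta\nu\circ\Psi_{\theta'}\,d\theta'.$$
Lemma 6 gives $[t_b]\lesssim t_b$ and $[g\circ\Psi_\theta]\lesssim(1+s)^k[g]\circ\Psi_\theta$. Since $s\langle v\rangle\lesssim1+s$, it also gives
$$[E]\le\big(1+\lambda C(\nu,k)(1+s)^{2k}\big)E.$$
The first estimate follows when $\lambda C(\nu,k)\le1$. The second follows in the same way, because $x_b\in\mathcal A$ and $t_b$ is tame. Tameness also gives $[\chi(s/\eta)]\lesssim1_{s\le\eta}$.

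For the flux, note that in the collar
$$X\int H\,(v\cdot n)_+\,dv=\int(X^\sharp H)\,(v\cdot n)_+\,dv.\tag{3.6}$$
The fields $e_i\times N$ span the tangent spaces of the level surfaces of $\rho$. So the restrictions of $\int H(v\cdot n)_+dv$ to these surfaces are bounded in $C^\infty$. They converge pointwise to $j[H]$ as $\rho\to0$, and hence locally with all derivatives. ∎

Since $\min(1,t_b)\lesssim\langle v\rangle^{-1}$, the operator $\mathcal T$ gains one power of $\langle v\rangle$.

## 4. A Leibniz inequality for collisions

Put $\Theta=1+(|p|+|q|)/(1+|v|)$. By (2.1), $\Theta\lesssim\langle v_*\rangle$.

**Proposition 8.** *Let $B$ be admissible and let $f,g$ be smooth on $\mathcal P$. Then $Q_B(f,g)$ is smooth on $\mathcal P$ and*
$$[Q_B(f,g)]\le C_k\iint\delta(a\cdot b)\,B_k\,\Theta^k\,[f](p)\,[g](q)\,da\,db,\tag{4.1}$$
*provided the right side is locally bounded for every $k$. The constant is independent of $B$ and $\lambda$.*

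*Proof.* Since $[\chi_L]\lesssim1$, we may assume that $f,g$ have compact velocity support in $\mathbb R^3\setminus\{0\}$. The general case follows by letting $L\to\infty$. The differentiations under the integral below are then justified.

**Step 1: reduction to vertical fields.** By rotation invariance, horizontal fields satisfy the exact Leibniz rule for $Q_B$. By Lemma 5(b), we may apply them first.

Fix $(t,x)$. Let $|f|_l$ be the sum of the absolute values of the vertical derivatives of order at most $l$. It suffices to prove, at each $v^0\ne0$,
$$|Q_B(f,g)|_l\lesssim\sum_{l_1+l_2\le l}\iint\delta(a\cdot b)\,B_l\,\Theta^l\,|f|_{l_1}(p)\,|g|_{l_2}(q)\,da\,db.\tag{4.2}$$

Call the following fields *rigid*: the dilation $D=v\cdot\nabla_v$, the rotation $J=(n\times v)\cdot\nabla_v$, and $\rho J_i=\rho(e_i\times v)\cdot\nabla_v$. They are bounded combinations of vertical fields, with coefficients independent of $v$. The rotations satisfy the Leibniz rule. So does $D$, apart from the extra term $Q_{4B+s_1\partial_1B+s_2\partial_2B}(f,g)$. Rigid derivatives therefore obey (4.2).

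**Step 2: reduction to two kinds of derivative.** We use an elementary fact. Suppose finitely many vector fields have bounded jets at $0\in\mathbb R^3$, and each coordinate vector at $0$ is a bounded combination of them. We then say that they *span uniformly*. Some three of them have determinant bounded below. In any prescribed order, their monomials $Y_1^{l_1}Y_2^{l_2}Y_3^{l_3}$ of degree at most $l$ control all derivatives of order at most $l$ at $0$. This follows by induction on $l$.

Let $r=|v^0|$. Outside the collar, the rigid fields span uniformly in the coordinates $(v-v^0)/r$, and (4.2) follows.

In the collar, write $v=v_1+v_2$, with $v_1\parallel n$ and $v_2\perp n$. For the rest of this proof, the subscripts $1,2,i,j$ denote these two blocks. Put
$$\epsilon_1=\min(\sqrt\rho,\mu),\qquad\epsilon_2=\mu,\qquad r_i(v)=|v_i|+(\rho+\epsilon_i)|v|.$$
Since $\sigma\simeq\min(\sqrt\rho+|v_1|/|v|,\mu)$, we have $r_i\simeq|v_i|+(\rho+\sigma)|v|$.

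Use the coordinates $(v_i-v_i^0)/r_i(v^0)$. The linear vertical fields have bounded affine coefficients. The functions $|v|^2$ and $\alpha^2|v|^2$, divided by their values at $v^0$, are quadratic polynomials with bounded coefficients. So the fields $\sigma|v|\nabla_v$ also have bounded jets. The vertical fields span uniformly, and hence
$$|f|_l\simeq\sum_{l_1+l_2\le l}r_1^{l_1}r_2^{l_2}|\nabla_1^{l_1}\nabla_2^{l_2}f|.\tag{4.3}$$

There are two cases, with $\epsilon_i$ evaluated at $v^0$.

(i) $|v_i^0|\ge(\rho+\epsilon_i)r/20$ for both $i$. Then $v_1\cdot\nabla_1$, $D$ and $J$ span uniformly.

(ii) For some $i$, $|v_i^0|<(\rho+\epsilon_i)r/20\le r/10$. Let $j$ be the other block. Then $D$ and $J$ give the $j$-directions modulo the $i$-directions. If $\rho\ge\epsilon_i$, the rigid fields give the $i$-directions too. Otherwise the constant fields $\epsilon_ir\nabla_i$ do.

We apply the rigid fields first. It remains to bound the powers of $v_1\cdot\nabla_1$ in case (i), and of $\epsilon_ir\nabla_i$ in case (ii), by the right side of (4.2).

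In both cases we move $v^0$ to a point $v_\zeta$. We substitute $(a,b)\mapsto(a_\zeta,b_\zeta)$ so that $a_\zeta\cdot b_\zeta$ is a positive multiple of $a\cdot b$. Then we differentiate at $\zeta=0$. Write $p_\zeta=v_\zeta+a_\zeta$ and $q_\zeta=v_\zeta+b_\zeta$.

**Step 3: case (i).** Here $v_\zeta=e^\zeta v_1^0+v_2^0$. With $\chi_i(p)=\chi(|p_i|/|v_i^0|)$, decompose
$$f=(1-\chi_1)f+\chi_1(1-\chi_2)f+\chi_1\chi_2f,$$
and decompose $g$ likewise. The pair of last pieces contributes zero near $v^0$, since $a\cdot b>0$ on its support. By symmetry, we may assume that the piece of $f$ is supported where $|p_i|\ge|v_i^0|/20$ for some $i$. There $|a_i|\lesssim|p_i|$.

Take $b_\zeta=e^\zeta b_1+b_2$, and
$$a_\zeta=e^{-\zeta}a_1+a_2\quad(i=1),\qquad a_\zeta=e^\zeta a_1+e^{2\zeta}a_2\quad(i=2).$$
The measure $\delta(a\cdot b)\,da\,db$ is multiplied by a power of $e^\zeta$. We have $q_\zeta=e^\zeta q_1+q_2$, and respectively
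$$p_\zeta=e^\zeta v_1^0+e^{-\zeta}a_1+p_2,\qquad p_\zeta=e^\zeta p_1+v_2^0+e^{2\zeta}a_2.$$
In each block, every $\zeta$-derivative of $p_\zeta$ or $q_\zeta$ at $0$ is bounded by a constant times the length of that block of $p$ or $q$. The derivatives of the cutoffs, of $\log|a_\zeta|$ and of $\log|b_\zeta|$ are bounded. The chain rule and (4.3) give the required bound.

**Step 4: case (ii).** Here $v_\zeta=v^0+h$, where $h=\epsilon_ir\zeta$ and $\zeta$ lies in block $i$. Split $f=f^{\rm lo}+f^{\rm hi}$, with $f^{\rm lo}=\chi(|p|/r)f$. Split $g$ likewise.

By (2.1), the pair $(f^{\rm lo},g^{\rm lo})$ contributes zero near $v^0$. For $(f^{\rm hi},g^{\rm hi})$, keep $a,b$ fixed. This suffices because $\epsilon_i(v^0)r\lesssim r_i(p)$ for $|p|\ge r/20$.

By symmetry, only $(f^{\rm lo},g^{\rm hi})$ remains. Take $a_\zeta=a-h$, so that $p_\zeta=p$. On the support of the integrand at $\zeta=0$,
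$$|a|\simeq|a_j|\simeq r,\qquad|q|\ge0.9\,r,\qquad\epsilon_i|b|\lesssim\frac{r|q|}{1+r}\le r\Theta.\tag{4.4}$$
Split $g^{\rm hi}$ once more, using $\chi(|q_j|/r)$.

*The piece where $|q_j|\ge r/20$.* Take
$$b_\zeta=b+(h\cdot b)\frac{a_j}{|a_j|^2}.$$
Then $a_\zeta\cdot b_\zeta=a\cdot b$, and the Jacobian is $1$. The point $q_\zeta$ is affine in $\zeta$. Its derivative in block $i$ is $O(r_i(q))$. By (4.4), its derivative in block $j$ is $O(r\Theta)=O(|q_j|\Theta)$.

*The piece where $|q_j|\le r/10$.* Here $a_j\cdot b_j\ge r^2/2$ and $|q_i|\simeq|q|$. Take
$$b_\zeta=b_j+\kappa b_i,\qquad\kappa=\Big(1+\frac{h\cdot b_i}{a_j\cdot b_j}\Big)^{-1}.$$
By compact support, this is a valid substitution for small $\zeta$. Direct calculation gives $a_\zeta\cdot b_\zeta=\kappa\,a\cdot b$. The Jacobian is $\kappa^{1+\dim(\text{block }i)}$. By (4.4), $\partial_\zeta^\beta\kappa=O(\Theta^{|\beta|})$ at $0$. The point
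$$q_\zeta=q+h+(\kappa-1)b_i$$
moves only in block $i$, with derivatives $O(r_i(q)\Theta^{|\beta|})$.

For both pieces, the derivatives of order $|\beta|\ge1$ of the cutoffs, of $\log|a_\zeta|$ and of $\log|b_\zeta|$ are $O(\Theta^{|\beta|})$. The chain rule and (4.3) finish the proof. ∎

**Corollary 9.** *For $f,g\in\mathsf X_\infty$,*
$$[Q^+(f,g)]\lesssim\langle v\rangle e^{-c_1|v|^2}\|f\|_\lambda\|g\|_\lambda,\qquad[\nu[f]]\lesssim\langle v\rangle\|f\|_\lambda.$$
*The corresponding undifferentiated bounds hold on $\mathsf X_0$.*

*Proof.* By (2.1), $\max(|p|,|q|)\ge|v_*|/\sqrt2$. By Newton's theorem, the means of $|p|^{-1}$ and $|q|^{-1}$ over $e\in S^2$ are at most $2/|v_*|$. Hence
$$\int\mu(p)^{-1}\mu(q)^{-1}de\lesssim\mu(v_*)^{-2}.$$
For unit norms, the right side of (4.1) is therefore at most
$$Ce^{-c_1|v|^2}\int|v-v_*|^\gamma\langle v_*\rangle^k\mu(v_*)^{-2}e^{-c_1|v_*|^2}dv_*.$$
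This proves the first bound. For the second, use $B^\nu$. On its support $\Theta\lesssim\langle p\rangle$, so
$$[\nu[f]]\lesssim\int|v-p|^\gamma\langle p\rangle^k[f](p)\,dp.\qquad∎$$

## 5. Proof of Theorem 1

Fix $k$. We say that a linear or bilinear operator is *bounded by $C$* if

* it has norm at most $C$ on the spaces with index $0$;
* it preserves the spaces with index $\infty$;
* it has norm at most $C$ for $\|\cdot\|_\lambda$, for all sufficiently small $\lambda$.

Source terms are measured with the weight $\langle v\rangle w$.

### Step 1: subtracting a smooth function

The quotient $F/w$ tends to zero uniformly as $v\to0$ and as $v\to\infty$. By Lemma 4, for each small $\delta>0$ there is a G-smooth $F_0$, with compact velocity support, such that $H=F-F_0$ satisfies $\|H\|_0\le\delta$. To construct it, cut off in $v$, dilate slightly in $x$, and mollify, one-sidedly in $t$.

In Steps 1–3, $\mathcal T$ and $\mathcal W$ are formed with $\nu[F_0]$. Since $|\nu[H]|\lesssim\delta\langle v\rangle$, (2.3) gives $E(s)\le Ce^{-\nu_0s/2}$, uniformly for small $\delta$. Define
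$$KH=2Q^+(H,F_0)-F_0\,\nu[H],$$
$$\mathcal S(g,g')=\big(\mathcal Tg+\mathcal Wg',\ j[\mathcal Tg+\mathcal Wg']\big).$$
The pair $U=(H,j[H])\in\mathsf X_0\times\mathsf Y_0$ has norm $O(\delta)$ and satisfies
$$U=\mathcal LU+\mathcal B(U,U)+U_*.\tag{5.1}$$
Here
$$\mathcal L(H,u)=\mathcal S(KH,Mu),\qquad\mathcal B(U,U')=\mathcal S(Q(H,H'),0),$$
$$U_*=\mathcal S\big(S+Q(F_0,F_0)-(\partial_t+v\cdot\nabla_x)F_0,\ \ G+Mj[F_0]-F_0\big).$$

By Lemma 7 and Corollary 9, $U_*\in\mathsf X_\infty\times\mathsf Y_\infty$. The same results and (3.5) show that **$\mathcal L$ and $\mathcal B$ are bounded by a constant independent of $\delta$ and $F_0$.** The derivatives of $F_0$ affect only how small $\lambda$ must be.

### Step 2: the cube of $\mathcal L$

Call a bounded linear operator *negligible* if, for each $\varepsilon>0$, it is the sum of an operator bounded by $\varepsilon$ and an operator mapping the index-$0$ space into the index-$\infty$ space. This property is preserved by sums, by limits in the operator bound, and by composition with bounded operators on either side. We claim that $\mathcal L^3$ is negligible.

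First we approximate $K$, which is an integral operator in a velocity variable $p$. Define $K_L$ by multiplying its kernel by
$$\chi_L(v)\chi_L(p)\big(1-\chi(L|v-p|)\big).$$
The gain part of the original kernel is
$$2|a|^{-1}\int_{a^\perp}B(|a|,|b|)F_0(t,x,v+b)\,db,\qquad a=p-v.$$
So the kernel $K_L(t,x,v,p)$ is smooth up to $\partial\Omega$, has bounded derivatives, and is supported where $v,p$ lie in a compact subset of $\mathbb R^3\setminus\{0\}$.

On the support of $F_0(q)$, the variable $q$ is bounded. There (2.1) and $v_*=p-v+q$ give
$$\Theta^ke^{-c_1|p|^2}\le C(F_0)\,e^{-c_1|v|^2}e^{-c|p-v|^2}.$$
Apply Proposition 8, absorbing the cutoff in $|v-p|$ into $B$ or $B^\nu$. We obtain
$$\frac{[(K-K_L)H]}{\langle v\rangle w}\le C(F_0)\|H\|_\lambda\,\frac{\mu(v)}{\langle v\rangle}\int1_{\Delta_L}(v,p)\frac{e^{-c|p-v|^2}}{|p-v|\,\mu(p)}\,dp.$$
Here $\Delta_L$ is the set where $\min(|v|,|p|,|v-p|)\le1/L$ or $\max(|v|,|p|)\ge L/20$.

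The integral is uniformly bounded. It tends to zero as $L\to\infty$, uniformly for $v$ in compact subsets of $\mathbb R^3\setminus\{0\}$. The prefactor vanishes as $v\to0$ and as $v\to\infty$. The same estimate holds on $\mathsf X_0$. Thus $K-K_L$ is bounded by $o(1)$.

Now write
$$\mathcal L=\begin{pmatrix}\mathcal TK&\mathcal WM\\ j\,\mathcal TK&j\,\mathcal WM\end{pmatrix}=\begin{pmatrix}L_{11}&L_{12}\\L_{21}&L_{22}\end{pmatrix}.$$
Let $\mathcal T^\eta$ be $\mathcal T$ with $1-\chi(s/\eta)$ inserted. By Lemma 7, $(\mathcal T-\mathcal T^\eta)K_L$ and its flux are bounded by $C(L,F_0)\eta$.

By (2.4), $K_L\mathcal T^\eta K_LH(t,x,v)$ is the integral of $H(t',y,p')$ against
$$s^{-3}\big(1-\chi(s/\eta)\big)\,K_L(t,x,v,p)\,E(s)\,K_L(t',y,p,p'),$$
where $s=t-t'>0$, $p=(x-y)/s$, and $E$ is taken along the velocity $p$. By convexity, $y$ ranges over all of $\Omega$, whatever $x$ is. The kernel has bounded derivatives of all orders in $(t,x,v)$, and $s$ stays in a compact subset of $(0,\infty)$. This operator is therefore smoothing, and $L_{11}^2$ is negligible.

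Replacing the first factor $K_L$ by $p\cdot n(x)$, for $x\in\partial\Omega$, shows that $L_{21}$ is negligible.

Finally, split $L_{22}$ with $\chi(t_b/\eta)$. In the collar, $v\cdot n>0$ implies $\ell\gtrsim|m|$. By Lemma 7, the part with $t_b\le\eta$ is bounded by
$$C\sup_{\rho(x)<\rho_0}\int_{|m|\le C\eta|v|}|v|\,w\,dv=o(1).$$
By (2.4), the other part has the kernel
$$\big(1-\chi(s/\eta)\big)s^{-5}\,\big((x-y)\cdot n(x)\big)\big((y-x)\cdot n(y)\big)\,E(s)\,M\Big(t',y,\frac{x-y}s\Big).$$
It is smooth, and all its derivatives are $O(e^{-cs})$. So $L_{22}$ is negligible.

Every term in every entry of $\mathcal L^3$ contains $L_{21}$, $L_{22}$ or $L_{11}^2$. This proves the claim.

### Step 3: contraction

Put $\mathcal B'=(1+\mathcal L+\mathcal L^2)\mathcal B$. It is bounded by a constant $C_*$ independent of $\delta$. Fix $\delta$ so small that
$$\|U\|_0\le\delta_*:=\frac1{100C_*}.$$
Write $\mathcal L^3=\mathcal R+\mathcal E$, with $\mathcal R$ smoothing and $\mathcal E$ bounded by $\frac14$. Iterating (5.1) gives
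$$U=V+\mathcal EU+\mathcal B'(U,U),$$
where
$$V=\mathcal RU+(1+\mathcal L+\mathcal L^2)U_*\in\mathsf X_\infty\times\mathsf Y_\infty.$$
The equation itself shows that $\|V\|_0\le\frac32\delta_*$. By (3.5), we can choose $\lambda$ so small that the operator bounds hold and $\|V\|_\lambda\le2\delta_*$.

Define $U_0=0$ and $U_{i+1}=V+\mathcal EU_i+\mathcal B'(U_i,U_i)$. These functions are smooth. By induction,
$$\|U_i\|_\lambda\le4\delta_*,\qquad\|U_{i+1}-U\|_0\le\Big(\frac14+\frac5{100}\Big)\|U_i-U\|_0.$$
By the Arzelà–Ascoli theorem, $U$ is $C^{k-1}$ and inherits the bounds of order at most $k-1$. Since $k$ is arbitrary, $F\in\mathsf X_\infty$ and $j[F]\in\mathsf Y_\infty$.

Corollary 9 now gives
$$|Z^\beta Q^+(F,F)|\lesssim\langle v\rangle e^{-c_1|v|^2},\qquad|Z^\beta\nu[F]|\lesssim\langle v\rangle.\tag{5.2}$$
Lemma 7, applied to (2.2), proves (1.2). The assertion about moments follows from $XF_\varphi=\int X^\sharp(\varphi F)\,dv$.

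### Step 4: smoothness at $v=0$

From now on, $\mathcal O$ denotes any Gaussian function. Integrating over $b\in a^\perp$ and using $|v|^2\le|p|^2+|q|^2$, we have, for $h\ge0$,
$$|Q^+(h\mathcal O,\mathcal O)|(v)\lesssim e^{-c|v|^2}\int\frac{h(p)e^{-c|p|^2}}{|p-v|}\,dp.\tag{5.3}$$

The estimates in this step are locally uniform in $x\in\Omega$. By (1.2),
$$\partial_{t,x}^\beta\nabla_v^lF=|v|^{-l}\mathcal O\quad\text{for all }\beta,l.$$
Suppose inductively that the derivatives with at most $l$ velocity derivatives are $\mathcal O$, for every $\beta$. Interpolate with a very high derivative on balls of radius $|v|/2$. This gives
$$\partial^\beta_{t,x}\nabla_v^{l+1}F=|v|^{-3/2}\mathcal O.$$
These are also the weak derivatives across $v=0$.

By translation invariance and (5.3), the corresponding derivatives of $Q^+(F,F)$ and $\nu[F]$ are bounded near $v=0$.

Near a small $v^0\ne0$, use Duhamel's formula over the fixed time $s_0=c/|v^0|$. Choose $c$ so that the segment stays in a fixed compact subset of $\Omega$:
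$$F=E(s_0)F(t-s_0,x-s_0v,v)+\int_0^{s_0}E(s)\,(Q^+(F,F)+S)(t-s,x-sv,v)\,ds.$$
Apply $\partial_{t,x}^\beta\nabla_v^{l+1}$. By (2.3), the first term is at most a power of $|v^0|^{-1}$ times $e^{-\nu_0s_0}$. The integrand is at most a polynomial in $s$ times $e^{-\nu_0s}$. Both contributions are bounded, which closes the induction.

All derivatives of $F$ are thus bounded near $v=0$, so $F$ extends smoothly there. ∎

## 6. Proof of Theorem 2

Extend $j[F]$ smoothly to $I\times\overline\Omega$. Then $F^{\rm in}$ is G-smooth. With $\nu=\nu[F]$, put
$$f=F-F^{\rm in},\qquad R=Q^+(F,F)+S-(\partial_t+v\cdot\nabla_x+\nu)F^{\rm in}.$$
Then $f=\mathcal TR$, and $Z^\beta R=\mathcal O$ by (5.2).

At grazing boundary points $t_b=0$, so $F=F^{\rm in}$ there. Hence
$$\Lambda_\varphi=\int_{v\cdot n=0}\varphi R\,dv.$$
The argument following (3.6), applied to this plane integral, gives $\Lambda_\varphi\in C_b^\infty$.

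### Step 1: first derivatives

Since $\min(1,t_b)\lesssim\sigma/\mu$, Lemma 7 gives $Z^\beta f=(\sigma/\mu)\mathcal O$. Consequently, for the listed fields $X$,
$$\nabla_vf=|v|^{-2}\mathcal O,\qquad X\cdot\nabla_xf=\frac{\sigma+|X|}{|v|}\mathcal O.$$
In particular, $\rho\nabla_xf=\alpha|v|^{-1}\mathcal O$. In the collar, the equation and the tangential estimates give $(v\cdot n)\partial_nf=\mathcal O$. Use the first bound when $m^2\le\rho$ and the second otherwise. We obtain
$$\nabla_xF=\frac{\mathcal O}{\alpha|v|},\qquad\nabla_vF=\frac{\mathcal O}{|v|^2}.\tag{6.1}$$
Bounds of this form were proved near equilibrium in [3].

In the block notation of Section 4,
$$\alpha|p|\gtrsim|p_1|^{1-2\varepsilon}(\sqrt\rho\,|p_2|)^{2\varepsilon}.$$
Insert (6.1) in (5.3), using $|p-v|\ge|p_2-v_2|$ for the $x$-derivative. For small $\varepsilon>0$ we get the first two bounds in
$$\nabla_xR=\rho^{-\varepsilon}\mathcal O,\quad\nabla_vR=|v|^{-1}\mathcal O,\quad\nabla_x^2R=\rho^{-2}\mathcal O,\quad\partial_tR=\mathcal O.\tag{6.2}$$
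The last two follow from $Z^\beta R=\mathcal O$. The function $\nu$ satisfies the same bounds with $C\langle v\rangle^2$ in place of $\mathcal O$. In particular, $R$ and $\nu$ are Hölder in $x\in\overline\Omega$ with every exponent below $1$.

Let $W=E(s)R(t-s,x-sv,v)$. Since $\nabla_xt_b=n(x_b)/(v\cdot n(x_b))$, we have $\nabla_x\int\varphi f\,dv=P_1+P_2$, where
$$P_1=\int\varphi\,W|_{s=t_b}\frac{n(x_b)}{v\cdot n(x_b)}\,dv,\qquad P_2=\int\!\!\int_0^{t_b}\varphi\,\nabla_xW\,ds\,dv.$$
Fix $0<\theta<\frac12$.

### Step 2: $P_2$ is $C^\theta$ up to the wall

Choose $\varepsilon$ so that $\kappa=2\theta+\varepsilon<1$. By (6.2) and the concavity of $\rho$,
$$|\nabla_xR(y)-\nabla_xR(y')|\le|y-y'|^\theta\big(\rho(y)^{-\kappa}+\rho(y')^{-\kappa}\big)\mathcal O.$$
The analogous bound holds for $\nabla_x\nu$. Concavity also gives $\rho(x-\tau v)\ge(\tau/s)\rho(x-sv)$ for $0\le\tau\le s$. Hence
$$\int_0^s\rho(x-\tau v)^{-\kappa}d\tau\lesssim s\,\rho(x-sv)^{-\kappa}.$$
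If both $x-sv$ and $x'-sv$ lie in $\Omega$, these bounds and (2.3) yield
$$|\nabla_xW(x)-\nabla_xW(x')|\le|x-x'|^\theta\big(\rho(x-sv)^{-\kappa}+\rho(x'-sv)^{-\kappa}\big)\mathcal O.$$
If only $x-sv$ lies in $\Omega$, then $\rho(x-sv)\lesssim|x-x'|$. In that case
$$|\nabla_xW(x)|\le|x-x'|^\theta\rho(x-sv)^{-\kappa}\mathcal O.$$
Finally, (2.4) gives
$$\int\!\!\int_0^{t_b}e^{-c|v|^2}\rho(x-sv)^{-\kappa}ds\,dv\lesssim\int_\Omega\frac{\rho(y)^{-\kappa}}{|x-y|^2}dy\lesssim1.$$
For the last bound, integrate first over the level surfaces of $\rho$ in the collar, which costs only a logarithm. Thus $P_2\in C^\theta(\overline\Omega)$, uniformly in $t$.

### Step 3: $P_1$ produces the logarithm

By (2.4),
$$P_1=-\int_{\partial\Omega}\frac{n(y)}{|x-y|^2}\,\Phi\Big(x,y,\frac{x-y}{|x-y|}\Big)dS_y.$$
Here, with $s=|x-y|/r$,
$$\Phi(x,y,\omega)=\int_0^\infty\varphi(r\omega)\,e^{-s\int_0^1\nu(t-\tau s,\,x+\tau(y-x),\,r\omega)d\tau}\,R(t-s,y,r\omega)\,r\,dr.$$
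As in (2.3), the exponential is at most $Ce^{-\nu_0s}$ for every $\omega$. By (6.2), $\Phi$ is $C^{2\theta}$ on $\overline\Omega\times\partial\Omega\times S^2$. The factor $1/r$ that arises on varying $s$ is absorbed by $r\,dr$.

Let $x=y_0-dn_0$, with $n_0=n(y_0)$. Parametrize $\partial\Omega$ near $y_0$ as a graph over $\xi\in n_0^\perp$, $|\xi|<c$. The rest of $\partial\Omega$ contributes a constant plus $O(d^{2\theta})$.

Let $k(d,\xi)$ be the integrand of $P_1$, including the area element. With $\varrho=(d^2+|\xi|^2)^{1/2}$, put
$$k_0(d,\xi)=-\frac{n_0}{\varrho^2}\,\Phi\Big(y_0,y_0,-\frac{\xi+dn_0}\varrho\Big).$$
Since $x-y=-\xi-dn_0+O(|\xi|^2)$, we have $|k-k_0|\lesssim\varrho^{2\theta-2}$. For $|\xi|\ge d$ we also have
$$|k(d,\xi)-k(0,\xi)|+|k_0(d,\xi)-k_0(0,\xi)|\lesssim d^{2\theta}|\xi|^{-2-2\theta}.$$
Splitting at $|\xi|=\sqrt d$ shows that $\int(k-k_0)\,d\xi$ equals its value at $d=0$ plus $O(d^\theta)$.

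The function $k_0$ is homogeneous of degree $-2$. Therefore
$$\int_{|\xi|<c}k_0(d,\xi)\,d\xi=\int_{|\xi|<c/d}k_0(1,\xi)\,d\xi=\log\frac1d\int_{|\xi|=1}k_0(0,\xi)+\text{const}+O(d^{2\theta}).$$
By polar coordinates in $n_0^\perp$, the circle integral is $-n_0\Lambda_\varphi(t,y_0)$.

The moments of $F^{\rm in}$ are smooth, and $\partial_d=-n_0\cdot\nabla_x$. We conclude that, uniformly in $(t,y)$,
$$u(t,y,d):=\partial_dF_\varphi-\Lambda_\varphi\log(1/d)=a(t,y)+O(d^\theta),\tag{6.3}$$
with $a$ bounded.

### Step 4: differentiating the expansion

By Theorem 1, all derivatives of $u$ in the variables $(t,y,\log d)$ are $O(d^{-1})$. On unit boxes in these variables we use the Landau–Kolmogorov inequalities. If a function is $O(d^\theta)$ and all its derivatives are $O(d^{-1})$, then each derivative is $O(d^{\theta-\varepsilon})$ for every $\varepsilon>0$.

Apply this first to $u-a$, in the single variable $\log d$. It gives $d\partial_du=O(d^{\theta-\varepsilon})$. Apply it next to $d\partial_du$, in all the variables. Every derivative of $d\partial_du$ is then $O(d^{\theta-2\varepsilon})$.

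Since $u-a=\int_0^d\partial_du$, the derivatives of $u-a$ satisfy the same bounds, and $a\in C_b^\infty$. Integrate (6.3) once more in $d$. As $\theta<\frac12$ is arbitrary, this proves Theorem 2, with $a_1=a+\Lambda_\varphi$. ∎

## 7. Proof of Theorem 3

**(a)** The flux $j\ge0$ is not zero almost everywhere. Otherwise the outgoing trace would vanish, and (2.2) would give first $Q^+(F,F)=0$ and then $F=0$.

By (2.2), $F(x,r\omega)\gtrsim j(x_b(x,\omega))$ for $1\le r\le2$. Uniform convexity gives
$$(y-x)\cdot n(y)\gtrsim|x-y|^2\qquad(x\in\overline\Omega,\ y\in\partial\Omega).$$
Hence the solid angle satisfies $d\omega\gtrsim|x-y|^{-1}dS_y$. Also $\int_1^2|v-r\omega|^\gamma dr\gtrsim1$. Therefore
$$\nu[F](x,v)\gtrsim\int_{\partial\Omega}j\,dS>0,$$
which is (H). For $x\in\partial\Omega$ we have $\omega\cdot n(x)\gtrsim|x-y|$, so the same computation gives $\inf j>0$.

Suppose $\nabla T_w(y)\ne0$. For $v$ tangent at $y$, the function $R$ of Section 6 is
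$$R=Q^+(F,F)-jM\Big\{\nu+v\cdot\nabla\log j+\Big(\frac{|v|^2}{2T_w^2}-\frac2{T_w}\Big)v\cdot\nabla T_w\Big\}.$$
Take $v=-r\nabla T_w(y)$, with $r$ large. The cubic term in the braces is negative and dominates the others, which are $O(r)$. Since $Q^+\ge0$, we get $R(y,v)>0$.

Thus $R(y,\cdot)$ is a nonzero continuous Gaussian function on the tangent plane. Its Fourier transform is entire and nonzero, so its polynomial moments cannot all vanish. These moments are the numbers $\Lambda_\varphi(y)$.

**(b)** The formal time derivatives of $F$ at $t=0$ are G-smooth with a common exponent, because each step of the recursion costs only a factor $\langle v\rangle$. By Borel's lemma, there is a G-smooth function on $t\le0$ that has this Taylor series at $t=0$ and equals a fixed Maxwellian for $t\le-1$. Extend $F$ by this function, and extend $M$ G-smoothly to negative times.

For $t<0$, define $S$ and $G$ so that (1.1) holds. By construction, $S$ vanishes to infinite order at $t=0$. By compatibility, $G$ is smooth across $t=0$ on the incoming set. The extended solution satisfies (H) with $t_0=-1$, so Theorems 1 and 2 apply. ∎

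## References

1. G. An, D. Lee, *The mixed convex-concave effect on the regularity of a Boltzmann solution*, arXiv:2311.10838.
2. H. Chen, J. Jin, *Stationary Vlasov–Poisson–Boltzmann system in a convex domain*, arXiv:2606.04960.
3. H. Chen, C. Kim, *Regularity of stationary Boltzmann equation in convex domains*, Arch. Ration. Mech. Anal. 244 (2022); arXiv:2006.09279.
4. H. Chen, C. Kim, *Gradient decay in the Boltzmann theory of non-isothermal boundary*, Arch. Ration. Mech. Anal. 248 (2024).
5. I-K. Chen, *Boundary singularity of moments for the linearized Boltzmann equation*, J. Stat. Phys. 153 (2013).
6. I-K. Chen, C.-H. Hsia, *Singularity of macroscopic variables near boundary for gases with cutoff hard potential*, SIAM J. Math. Anal. 47 (2015); arXiv:1406.5806.
7. I-K. Chen, C.-H. Hsia, D. Kawagoe, *Regularity for diffuse reflection boundary problem to the stationary linearized Boltzmann equation in a convex domain*, Ann. Inst. H. Poincaré C 36 (2019).
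8. I-K. Chen, T.-P. Liu, S. Takata, *Boundary singularity for thermal transpiration problem of the linearized Boltzmann equation*, Arch. Ration. Mech. Anal. 212 (2014).
9. R. Esposito, Y. Guo, C. Kim, R. Marra, *Non-isothermal boundary in the Boltzmann theory and Fourier law*, Comm. Math. Phys. 323 (2013).
10. F. Golse, P.-L. Lions, B. Perthame, R. Sentis, *Regularity of the moments of the solution of a transport equation*, J. Funct. Anal. 76 (1988).
11. Y. Guo, *Decay and continuity of the Boltzmann equation in bounded domains*, Arch. Ration. Mech. Anal. 197 (2010).
12. Y. Guo, C. Kim, D. Tonon, A. Trescases, *Regularity of the Boltzmann equation in convex domains*, Invent. Math. 207 (2017); arXiv:1212.1694.
13. C. Kim, *Formation and propagation of discontinuity for Boltzmann equation in non-convex domains*, Comm. Math. Phys. 308 (2011).
14. P.-L. Lions, *Compactness in Boltzmann's equation via Fourier integral operators and applications I*, J. Math. Kyoto Univ. 34 (1994).
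15. R. T. Seeley, *Extension of $C^\infty$ functions defined in a half space*, Proc. Amer. Math. Soc. 15 (1964).
16. S. Takata, H. Funagane, *Singular behaviour of a rarefied gas on a planar boundary*, J. Fluid Mech. 717 (2013).
17. S. Takata, S. Taguchi, *Gradient divergence of fluid-dynamic quantities in rarefied gases on smooth boundaries*, J. Stat. Phys. 168 (2017).
18. G. Vainikko, *Multidimensional Weakly Singular Integral Equations*, Lecture Notes in Math. 1549, Springer, 1993.
19. I. Vidav, *Spectra of perturbed semigroups with applications to transport theory*, J. Math. Anal. Appl. 30 (1970).
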